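# A $C^\infty$ connecting lemma for projective spaces and convex energy levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a $C^\infty$-generic Hamiltonian diffeomorphism of $\mathbb{CP}^n$, every hyperbolic periodic point has a transverse homoclinic point. Positive topological entropy holds on a $C^\infty$-open and dense set. The same is true on every closed semipositive manifold whose quantum cohomology has no character, and for the characteristic flows of strictly convex hypersurfaces in $\mathbb R^{2n}$. This settles Poincaré's problem on the generic existence of homoclinic orbits for these phase spaces, in all dimensions.

## 1. Introduction

Poincaré conjectured that, in a generic Hamiltonian system, every hyperbolic periodic orbit has a transverse homoclinic orbit. See [X2] for the history. The best previous results are as follows.

- **The $C^1$ topology.** The conjecture was proved by Takens [T] and Xia [X1], with local perturbations that are not small in higher norms.
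- **The $C^\infty$ topology in low dimensions.** It was proved for the sphere by Robinson and Pixton [Ro, Pi], for the torus by Oliveira [Ol], and for all closed orientable surfaces by Le Calvez and Sambarino [LS]; see also [X2]. Colin, Dehornoy, Hryniewicz and Rechtman [CDHR] proved that positive entropy is $C^\infty$-open and dense for three-dimensional Reeb flows.
- **Higher dimensions.** Homoclinic orbits are known in special situations, for instance for rest points under convexity or contact-type hypotheses [HW, Li]. An arbitrary hyperbolic periodic orbit is known to force infinitely many periodic orbits. This is due to Ginzburg and Gürel [GG] for $\mathbb{CP}^n$ and some other monotone manifolds, and to Çineli, Ginzburg, Gürel and Mazzucchelli [CGGM] for convex hypersurfaces. Ginzburg and Gürel suggested that transverse homoclinic points might be $C^\infty$-generic [GG, §1.3].

To my knowledge, the $C^\infty$ statement was not known on any closed symplectic manifold of dimension at least four.

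### Results

Let $(M^{2n},\omega)$ be closed, connected and semipositive. This includes all monotone manifolds and all manifolds of dimension at most six. Put $\Gamma=H_2(M;\mathbb Z)/\text{torsion}$.

Let $\Lambda$ be the ring of series $\sum_{A\in\Gamma}c_Ae^A$, with $c_A\in\mathbb F_2$, having finitely many nonzero terms with $\omega(A)\le c$ for every $c$. It is a domain, complete for the valuation
$$\nu\Big(\sum c_Ae^A\Big)=\min\{\omega(A):c_A\ne0\}.$$
Let $\Lambda^j$ consist of the series supported on $\{2c_1(A)=j\}$.

Write $QH=H^*(M;\mathbb F_2)\otimes\Lambda$ for quantum cohomology. A *character* is a unital $\Lambda$-algebra homomorphism $\chi:QH\to\Lambda$ with $\chi(H^j)\subset\Lambda^j$ for all $j$. Our hypothesis is:

**(Q)** $QH$ has no character.

Condition (Q) holds whenever $\alpha^m=e^A$ for some $\alpha\in QH$ and some $A\notin m\Gamma$. Indeed, the terms of least area in $\chi(\alpha)$ would form a unit of $\mathbb F_2[\Gamma]$. Such a unit is a monomial $e^B$, and then $mB=A$.

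In the complex Grassmannian $\mathrm{Gr}(k,m)$, $0<k<m$, the top Chern class $\alpha$ of the dual tautological bundle satisfies $\alpha^m=e^{kA}$, where $A$ is the class of a line [Po]. By the quantum Künneth formula, this relation persists in products. So (Q) holds for $\mathbb{CP}^n$, for all complex Grassmannians, and for every semipositive product of one of these with a closed symplectic manifold. An example is $S^2\times P$ for any closed symplectic four-manifold $P$.

Let $O$ be a hyperbolic periodic orbit of $\varphi\in\mathrm{Ham}(M)$. Call a smooth function $g:M\to[0,\infty)$ *adapted* if it vanishes near $O$ and $O$ is the only full $\varphi$-orbit in $\{g=0\}$. Adapted functions exist because $O$ is an isolated invariant set. Let $\varphi_g^s$ be the Hamiltonian flow of $g$.

**Theorem A (connecting lemma).** *Assume (Q), let $g$ be adapted to $O$, and put $\varphi_s=\varphi_g^s\circ\varphi$. For almost every $s\in\mathbb R$, the map $\varphi_s$ has an orbit homoclinic to $O$. More precisely, the function*
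$$W(s)=\inf_{x\notin O}\ \sum_{j\in\mathbb Z}g(\varphi_s^jx)$$
*satisfies $\int_{\mathbb R}W\,ds\le C$, where $C$ depends only on $(M,\omega)$. For $\mathbb{CP}^n$ one can take $C$ to be three times the area of a line.*

**Theorem B.** *Assume (Q), and give $\mathrm{Ham}(M)$ the $C^\infty$ topology.*

1. *For a residual set of $\varphi$, every hyperbolic periodic point has a transverse homoclinic point.*
2. *An open and dense set of $\varphi$ have a horseshoe, hence positive topological entropy and exponential growth of periodic points.*

**Theorem C.** *Let $n\ge2$.*

1. *On a $C^\infty$-generic star-shaped hypersurface in $\mathbb R^{2n}$, every simple hyperbolic closed characteristic whose Conley–Zehnder index $\mu$ satisfies $|\mu|\ge3$ has a transverse homoclinic orbit.*
2. *On a $C^\infty$-generic strictly convex (positively curved) hypersurface, every hyperbolic closed characteristic has a transverse homoclinic orbit. An open and dense set of strictly convex hypersurfaces have positive topological entropy.*

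We do not prove Poincaré's stronger prediction that homoclinic points are dense in the stable manifold. Nor do we treat manifolds that fail (Q), such as $T^{2n}$.

### Method

The starting point is the idea of Çineli, Seyfaddini and Tanny [CST]. Along a monotone perturbation, the derivative of the action measures the time a periodic orbit spends in the perturbed region. A Floer-theoretic bound independent of the period therefore controls this time. The idea is related to Struwe's monotonicity trick [S].

We want long periodic orbits that spend bounded time away from $O$, since these converge to homoclinic orbits. The difficulty is that $O$ itself is such an orbit. We show that if there is no other, then Floer continuation maps have rank one up to an arbitrarily small error. The action of quantum cohomology on their image then produces a character.

The quantum action was applied to hyperbolic orbits in [GG], and bounded bar lengths in [CGGM].

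## 2. Floer-theoretic background

Our convention is $\omega(X_K,\cdot)=-dK$. Fix a component $\mathcal L$ of $C^1(S^1,M)$, a base loop in it, and a generic compatible almost complex structure $J$. In Sections 2–4, an *orbit* is a 1-periodic orbit in $\mathcal L$.

Let $K_\tau:S^1\times M\to\mathbb R$ equal $K_-$ for $\tau\le0$ and $K_+$ for $\tau\ge1$. Consider finite-energy solutions $u:\mathbb R\times S^1\to M$ of
$$\partial_\tau u+J(\partial_tu-X_{K_\tau}(u))=0$$
running from an orbit $x$ of $K_-$ to an orbit $y$ of $K_+$. If $K_\tau$ is independent of $\tau$, we call $u$ a *Floer trajectory*. The *drop* of $u$ is
$$D(u)=\int K_-(t,x)\,dt-\int K_+(t,y)\,dt+\int u^*\omega .$$
With $E(u)=\iint|\partial_\tau u|^2$, the energy identity reads
$$D(u)=E(u)-\iint(\partial_\tau K_\tau)(t,u)\,dt\,d\tau. \tag{1}$$

Trivialize $TM$ along the base loop, and join every orbit to that loop by a cylinder. This defines actions $\mathcal A(x)$, Conley–Zehnder indices $|x|$, and classes $[u]\in\Gamma$. We have
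$$D(u)=\mathcal A(x)-\mathcal A(y)+\omega([u]),\qquad \operatorname{ind}u=|x|-|y|+2c_1([u]).$$

We use the following standard facts.

**(F1)** For generic data, the free $\Lambda$-module $C(K)$ on the orbits is a complex, and continuation maps are chain maps [HS; MS, Ch. 12]. Rigid solutions are counted with coefficient $e^{[u]}$. The differential reverses the parity of the index, and continuation maps preserve it.

**(F2)** For $a\in H^j(M;\mathbb F_2)$, counting index-$j$ Floer trajectories with $u(0,0)$ on a cycle dual to $a$ gives a chain map $\kappa_a$, with $\kappa_1=\mathrm{id}$. Define it on a homogeneous basis and extend $\Lambda$-linearly. Then $\kappa_a\kappa_b$ is chain homotopic to $\kappa_{a*b}$, and $\kappa_a$ commutes with continuation maps up to chain homotopy [LO, PSS; see also GG, §§2.3–2.4]. The homotopies count solutions of the corresponding Floer or continuation equations with marked points, so they obey (1). Varying $J$ does not affect (1), and any Hamiltonian perturbation needed for transversality can be arbitrarily small.

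**(F3)** Near a nondegenerate orbit or a Morse–Bott circle of orbits, small perturbations of the Hamiltonian have local Floer complexes. The continuation solutions that stay near this set induce isomorphisms on local homology [F, CFHW].

For a $\Lambda$-linear map $T$ between Floer complexes, with matrix entries $T_{yx}$, put
$$\nu(T)=\min_{x,y}\big(\nu(T_{yx})+\mathcal A(x)-\mathcal A(y)\big).$$
Then $\nu(TT')\ge\nu(T)+\nu(T')$. If $T$ counts solutions of drop at least $d$, then $\nu(T)\ge d$.

We use the same notation for vectors and covectors, regarding $\Lambda$ as having one generator of action $0$. We also use it for exterior squares, with $\mathcal A(x\wedge x')=\mathcal A(x)+\mathcal A(x')$.

## 3. Continuation in small steps

Let $H_s$, $s\in I$, be a smooth family of Hamiltonians over a compact interval, with $\partial_sH_s\ge0$. The *weight* of a loop is
$$\mathrm{wt}_s(y)=\int_0^1\partial_sH_s(t,y(t))\,dt.$$
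Let $S$ be either one nondegenerate orbit or a finite union of Morse–Bott circles of orbits. Assume that $H_s$ is independent of $s$ near their graphs. Choose a small $C^0$-neighborhood $\mathcal U\subset\mathcal L$ of $S$ whose closure contains no other orbit of any $H_s$.

Suppose that $\rho:I\to\mathbb R$ is continuous and that
$$\mathrm{wt}_s(y)>\rho(s)\quad\text{for every $s\in I$ and every orbit $y\notin S$ of $H_s$.} \tag{$*$}$$

Subdivide $I$ by points $s_0>s_1>\dots>s_m$. Using one fixed cutoff function, let $\sigma_i(\tau)$ decrease from $s_{i-1}$ to $s_i$ as $\tau$ runs through $[0,1]$. Choose generic Hamiltonians $K_i$ near $H_{s_i}$. Join $K_{i-1}$ to $K_i$ by a generic homotopy
$$H_{\sigma_i(\tau)}+r^i_\tau,\qquad \|r^i\|_{C^4}\le\varepsilon,$$
constant in $\tau$ outside $[0,1]$. Let $\Phi_i:C(K_{i-1})\to C(K_i)$ be the continuation map, and put $\rho_i=\int_{s_i}^{s_{i-1}}\rho$.

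Call a solution *local* if $u(\tau,\cdot)\in\mathcal U$ for all $\tau$.

**Lemma 1.** *There is $\hbar>0$ such that the following holds for every sufficiently fine subdivision and all small $\varepsilon$. Let $u$ be one of these continuation solutions, or a Floer trajectory of some $K_i$.*

1. *$D(u)\ge-\varepsilon$.*
2. *If $u$ meets $\mathcal U$ but is not local, then $D(u)\ge\hbar-\varepsilon$.*
3. *If $u$ is a nonlocal solution for the $i$-th homotopy, then $D(u)\ge\rho_i-\varepsilon$.*

*Suppose that $\mathcal L$ consists of contractible loops and $\omega|_{\pi_2}=0$. If $(*)$ is assumed only for orbits with action in a closed interval $\mathcal N$, the conclusions hold for solutions whose two ends have action in $\mathcal N$.*

*Proof.* For a Floer trajectory, take $\sigma_i$ constant. By (1),
$$D(u)\ge E(u)+\int|\sigma_i'(\tau)|\,\mathrm{wt}_{\sigma_i(\tau)}(u(\tau,\cdot))\,d\tau-\varepsilon. \tag{2}$$
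This proves assertion 1.

The sets $I\times\mathcal U$ and
$$\mathcal V=\{(s,y):y\notin\overline{\mathcal U},\ \mathrm{wt}_s(y)>\rho(s)\}$$
are open and disjoint. By $(*)$, their union contains every pair $(s,y)$ with $y$ an orbit of $H_s$.

We claim that there is $\hbar>0$ with this property: if $E(u)$, $\varepsilon$ and the mesh are all less than $\hbar$, then $(\sigma_i(\tau),u(\tau,\cdot))$ lies in this union for every $\tau$.

Otherwise, take a sequence of counterexamples along which all three quantities tend to zero. Translate so that the failure occurs at $\tau=0$. There is no bubbling, because the energy tends to zero. A subsequence therefore converges in $C^1_{\rm loc}$ to a zero-energy solution for some $H_s$, that is, to an orbit. This contradicts the openness of the union.

By connectedness, a solution of energy less than $\hbar$ is either local or stays in $\mathcal V$. With (2), this gives assertion 2. If $u$ stays in $\mathcal V$, then (2) gives $D(u)\ge\rho_i-\varepsilon$. If $E(u)\ge\hbar$, the same bound holds once the mesh is so small that every $\rho_i\le\hbar$. This proves assertion 3.

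In the last statement of the lemma, the action along $u$ is nonincreasing up to an error $\varepsilon$. So the limiting orbit in the claim has action in $\mathcal N$, and the proof is unchanged. ∎

From now on, once a subdivision is fixed, $\delta$ denotes positive quantities that tend to zero with $\varepsilon$.

## 4. A uniform bound

**Proposition 2.** *Assume (Q). There is a constant $C=C(M,\omega)$ such that $\int_I\rho\le C$ whenever $(*)$ holds with $S=\{z\}$ a single nondegenerate orbit. For $\mathbb{CP}^n$ one can take $C$ to be three times the area of a line.*

*Proof.* Write $\int_I\rho=3L$, and assume $L>0$. Take $z$ as the base loop, and add a constant to the Hamiltonians so that its action is zero.

For small $\varepsilon$, each $K_i$ has exactly one orbit $z_i$ in $\overline{\mathcal U}$, and it is close to $z$. Join it to $z$ by a short cylinder. Then $|\mathcal A(z_i)|\le\delta$, and all the $z_i$ have the same index.

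Split $I$ into three consecutive intervals, on each of which $\rho$ has integral $L$. Include their endpoints in the subdivision. Composing the maps $\Phi_i$ over these intervals gives
$$C(K_0)\xrightarrow{\Psi_1}C'\xrightarrow{\Psi_2}C''\xrightarrow{\Psi_3}C(K_m).$$

**Step 1: each $\Psi_j$ has almost rank one.** Every entry of $\Phi_i$, except the one from $z_{i-1}$ to $z_i$, counts only nonlocal solutions. Each of the two products in a $2\times2$ minor contains such an entry. Lemma 1 therefore gives
$$\nu(\Phi_i)\ge-\varepsilon,\qquad \nu(\Phi_i^{\rm opp})\ge\rho_i-\varepsilon,\qquad \nu(\wedge^2\Phi_i)\ge\rho_i-2\varepsilon.$$
Here "opp" denotes restriction to the generators whose parity is opposite to that of $z$. Both this restriction and $\wedge^2$ respect composition. Hence
$$\nu(\Psi_j)\ge-\delta,\qquad \nu(\Psi_j^{\rm opp})\ge L-\delta,\qquad \nu(\wedge^2\Psi_j)\ge L-\delta. \tag{3}$$

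**Step 2: an approximate cycle and cocycle.** Let $z_m^*$ extract the coefficient of $z_m$, and put
$$v=\Psi_1z_0\in C',\qquad w=z_m^*\Psi_3:C''\to\Lambda.$$
Then $\nu(v),\nu(w)\ge-\delta$. The expressions $\partial v=\Psi_1\partial z_0$ and $w\partial=z_m^*\partial\Psi_3$ involve only $\Psi_1^{\rm opp}$ and $\Psi_3^{\rm opp}$. Thus
$$\nu(\partial v)\ge L-\delta,\qquad \nu(w\partial)\ge L-\delta.$$
For $\lambda,\lambda'\in\Lambda$, write $\lambda\equiv\lambda'$ if $\nu(\lambda-\lambda')\ge L-\delta$. For any $R:C'\to C''$ with $\nu(R)\ge-\delta$, we obtain
$$w(\partial R+R\partial)v\equiv0. \tag{4}$$

**Step 3: an approximate character.** Define a $\Lambda$-linear map $f:QH\to\Lambda$ by
$$f(a)=w\Psi_2\kappa_av.$$
For $a\in H^j$, this counts chains of solutions from $z_0$ to $z_m$ of total index $j$. So $f(a)\in\Lambda^j$ and $\nu(f(a))\ge-\delta$.

Consider $f(1)=z_m^*\Phi_m\cdots\Phi_1z_0$. By (F3), the chains made entirely of local solutions contribute $1$. In any other chain, the first nonlocal solution starts in $\mathcal U$. By Lemma 1, the total drop is then at least $\hbar-\delta$, so the total class has positive area when $\varepsilon$ is small. Hence $f(1)$ equals $1$ plus terms of positive valuation. It is a unit of $\Lambda^0$ of valuation zero.

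Let $a,b$ belong to a fixed homogeneous basis of $H^*(M;\mathbb F_2)$. Apply $\wedge^2\Psi_2$ to $v\wedge\kappa_bv$, and evaluate $w\wedge w\kappa_a$ on the result. By (3),
$$(w\Psi_2v)\,(w\kappa_a\Psi_2\kappa_bv)\equiv(w\kappa_a\Psi_2v)\,(w\Psi_2\kappa_bv).$$
By (F2) and (1), there are chain homotopies
$$\kappa_a\Psi_2\simeq\Psi_2\kappa_a,\qquad \kappa_a\Psi_2\kappa_b\simeq\Psi_2\kappa_{a*b},$$
both with $\nu\ge-\delta$. So (4) gives $f(1)f(a*b)\equiv f(a)f(b)$. The map $\chi=f/f(1)$ therefore satisfies
$$\chi(1)=1,\qquad \chi(H^j)\subset\Lambda^j,\qquad \nu\big(\chi(a*b)-\chi(a)\chi(b)\big)\ge L-\delta. \tag{5}$$

**Step 4: bounding $L$.** Suppose that $L$ can be arbitrarily large. Then there are maps $\chi_i$ as in (5) whose errors tend to zero in $\Lambda$. Their values on the basis have valuation at least $-1$.

Fix a basis element $a$. Let $M_a$ be the matrix of multiplication by $a$, and let $\xi_i$ be the row vector of values of $\chi_i$ on the basis. Then
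$$\xi_i\big(M_a-\chi_i(a)\,\mathrm{Id}\big)\to0.$$
Multiply by the adjugate matrix, and look at the entry corresponding to $\chi_i(1)=1$. This gives $\det(M_a-\chi_i(a)\,\mathrm{Id})\to0$.

Extend $\nu$ to an algebraic closure of the fraction field of $\Lambda$, and factor the characteristic polynomial of $M_a$. A subsequence of $\chi_i(a)$ must converge to one of its finitely many roots. This subsequence is Cauchy, so it converges in $\Lambda$.

Doing this for each basis element, we obtain a limit of the $\chi_i$. By (5) it is a character, contradicting (Q). Hence $L$ is bounded in terms of $(M,\omega)$.

For $\mathbb{CP}^n$, let $\alpha$ be the hyperplane class and $A$ the class of a line. Since $\Lambda^2=0$, we have $\chi(\alpha)=0$. Applying (5) to $\alpha*\alpha^n=e^A$ gives $\omega(A)\ge L-\delta$. Letting $\varepsilon\to0$ gives $L\le\omega(A)$. ∎

## 5. Proof of Theorem A

Let $Z=\{g=0\}$. Since $g\ge0$, the flow $\varphi_g^s$ fixes $Z$ pointwise. So $O$ is the only full $\varphi_s$-orbit in $Z$, for every $s$.

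Suppose that $x\notin O$ and $\sum_jg(\varphi_s^jx)<\infty$. The forward and backward limit sets of $x$ are invariant subsets of $Z$, so both equal $O$. Thus $x$ is homoclinic to $O$. It therefore suffices to prove the bound on $\int W$.

Let $q$ be the period of $O$, and fix $p\in O$. Choose a smooth $g'\ge0$ that vanishes near $p$ and equals $1$ near $O\setminus\{p\}$. Choose an open neighborhood $U$ of $O$ on which $g=0$ and $g'$ is locally constant.

Every $\varphi_s$-orbit other than $O$ leaves $U$. So $W(s)$ is the minimum, over the compact set $M\setminus U$, of a function lower semicontinuous in $(s,x)$. Hence $W$ is lower semicontinuous. It is enough to show that $\int_I\rho\le C$ for every compact interval $I$ and every continuous $\rho<W$ on $I$.

Generate $\varphi$ by a 1-periodic Hamiltonian $H$ that vanishes for $t\in[\frac12,1]$. Let $b\ge0$ be a 1-periodic function of integral $1$, supported in $(\frac12,1)$ modulo $\mathbb Z$. For $k\in\mathbb N$, put
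$$g_j=\begin{cases}g+k^{-1/2}g'&\text{if }q\mid j,\\ g&\text{otherwise,}\end{cases}$$
and define
$$H_s(t,x)=H(t,x)+s\,b(t)\,g_j(x)\qquad\text{for }t\in[j-1,j].$$
The term $g'$ serves to distinguish $p$ from the other points of $O$.

Regard $H_s$ as $kq$-periodic. Rescaling its period to one does not change weights. Its periodic orbits correspond to sequences $(x_j)_{j\in\mathbb Z/kq}$ with
$$x_j=\varphi^s_{g_j}\varphi(x_{j-1}),$$
and the weight of such an orbit is $\sum_{j=1}^{kq}g_j(x_j)$.

The orbit $z$ given by $x_j=\varphi^jp$ is nondegenerate, because $O$ is hyperbolic. The family $H_s$ is independent of $s$ near its graph.

We claim that $(*)$ holds with $S=\{z\}$ when $k$ is large. If not, then for infinitely many $k$ there are $s_k\in I$ and an orbit $(x_j^k)\ne z$ of weight at most $\rho(s_k)$.

Suppose that this sequence lies in $U$. Then it is a $\varphi$-orbit in $Z$, so it runs along $O$, with $x_0^k\ne p$. Its weight is $k\cdot k^{-1/2}=\sqrt k$, which is impossible for large $k$.

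So there is an index $j_k$ with $x^k_{j_k}\notin U$. Pass to a subsequence with $s_k\to s$ and $x^k_{j_k}\to x\notin U$. Since $g_j\to g$ in $C^\infty$, uniformly in $j$, we have $x^k_{j_k+j}\to\varphi_s^jx$ for every fixed $j$. Since the periods tend to infinity,
$$\sum_{|j|\le N}g(\varphi_s^jx)\le\rho(s)\qquad\text{for all }N.$$
Thus $W(s)\le\rho(s)$, a contradiction.

This proves the claim. Proposition 2 now gives $\int_I\rho\le C$. ∎

**Remark.** The almost-everywhere conclusion also holds for compactly supported Hamiltonian diffeomorphisms of $\mathbb R^{2n}$ and $T^*T^n$, if $g=1$ outside a compact set. Embed a bounded open set containing the relevant supports into a rescaled $\mathbb{CP}^n$. Its complement is fixed by $\varphi_s$, so the homoclinic orbit lies inside it.

## 6. Proof of Theorem B

We need two classical local arguments, included for completeness; compare [Z] for the second.

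Both use the following observation. Any symplectic matrix close to the identity is the derivative at $x$ of a $C^\infty$-small Hamiltonian diffeomorphism that fixes $x$ and is supported in a prescribed ball around $x$. To see this, cut off a quadratic Hamiltonian.

**Lemma 3.** *If $O$ has a homoclinic orbit, then an arbitrarily $C^\infty$-small Hamiltonian perturbation, supported away from $O$, gives each point of $O$ a transverse homoclinic point.*

*Proof.* Take $x\in W^u(p)\cap W^s(\varphi^ip)$ with $p\in O$ and $x\notin O$. Choose a ball around $x$ that misses the rest of its orbit closure. Replace $\varphi$ by $\psi\varphi$, where $\psi$ is supported in the ball and fixes $x$.

This preserves the orbit of $x$ and the space $T_xW^s$, and it replaces $T_xW^u$ by $D\psi(T_xW^u)$. Both spaces are Lagrangian, so a suitable small $\psi$ makes them transverse.

Now $W^u(\varphi^{ji}p)$ meets $W^s(\varphi^{(j+1)i}p)$ transversally for all $j$. These intersections form a cycle, and the inclination lemma [KH] finishes the proof. ∎

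**Lemma 4.** *Let $p$ be a fixed point of a local symplectomorphism $\psi$, and let $r\in\mathbb N$. Composing $\psi$ with the time-one map of an arbitrarily $C^r$-small Hamiltonian, supported near $p$, creates a hyperbolic periodic orbit near $p$.*

*Proof.* First perturb so that $A=D\psi(p)$ has simple eigenvalues. Arrange that those on the unit circle are $e^{\pm i\alpha_1},\dots,e^{\pm i\alpha_l}$, with $2\pi,\alpha_1,\dots,\alpha_l$ rationally independent. If $l=0$, we are done. Otherwise, write $\mathbb R^{2n}=E^c\oplus E^h$ for the splitting into elliptic and hyperbolic parts.

For any $N$, the Birkhoff normal form gives Darboux coordinates in which
$$\psi=A\circ\varphi_P^1+O(|x|^N).$$
Here $P$ is an $A$-invariant polynomial with no terms of degree below three. Take $N$ large compared with $r$. Cutting off a generating function of the remainder in a small ball removes the remainder near $0$, by an arbitrarily $C^r$-small perturbation.

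In eigencoordinates, $A$ multiplies any monomial linear in the $E^h$-variables by a number of modulus different from $1$. So $P$ has no such monomials, and $E^c$ is locally invariant. By rational independence, $P|_{E^c}$ depends only on the action variables $y=(y_1,\dots,y_l)$. Thus $\psi|_{E^c}$ has the form
$$(\theta,y)\mapsto(\theta+\nabla P_0(y),\,y)$$
for a polynomial $P_0$.

Fix $y^0$ with small positive entries. Compose with the flow of a small polynomial in $y$ of degree at most two, cut off outside a ball containing the torus $\{y=y^0\}\subset E^c$. In this way, arrange that $\nabla P_0(y^0)\in2\pi\mathbb Q^l$ and that $\operatorname{Hess}P_0(y^0)$ is invertible.

A point $x$ of this torus is now periodic, say of minimal period $q$. The derivative $D\psi^q(x)$ preserves $E^c$ and its symplectic complement $E^h$. On $E^h$ it is a product of matrices close to $A|_{E^h}$, so it is hyperbolic by the cone criterion. On $E^c$ it equals $\left(\begin{smallmatrix}1&B\\0&1\end{smallmatrix}\right)$, with $B$ symmetric and invertible.

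Finally, perturb near $x$, away from the rest of its orbit, by a map fixing $x$ with derivative
$$\begin{pmatrix}1&0\\ \eta B^{-1}&1\end{pmatrix}\oplus\mathrm{id},\qquad \eta>0\text{ small}.$$
The new eigenvalues on $E^c$ satisfy $\lambda+\lambda^{-1}=2+\eta$. So $x$ is hyperbolic. ∎

*Proof of Theorem B.* The group $\mathrm{Ham}(M)$ is a Baire space, being closed in the identity component of the symplectomorphism group [On].

Let $X$ be the space of triples $(\varphi,p,q)$, where $p$ is a hyperbolic periodic point of $\varphi$ of minimal period $q$. It is second countable. By the implicit function theorem, the projection $X\to\mathrm{Ham}(M)$ is a local homeomorphism.

The subset $Y\subset X$ where $p$ has a transverse homoclinic point is open. It is dense by Theorem A and Lemma 3, since $s$ can be arbitrarily small and $\varphi_s=\varphi$ near $O$. The projection of $X\setminus Y$ is therefore a countable union of nowhere dense sets. This proves part 1.

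Every Hamiltonian diffeomorphism of $M$ has a fixed point [PSS]. By Lemma 4, the projection of $X$ is dense. So the projection of $Y$ is open and dense. The Birkhoff–Smale theorem [KH] gives part 2. ∎

## 7. Proof of Theorem C

Write the hypersurface as $\Sigma=\{F=1\}$, with $F$ positive and homogeneous of degree two. On $\Sigma$, the field $X_F$ is the Reeb field of the radial Liouville form. Let $\gamma$ be a simple hyperbolic closed orbit of period $T$ and index $\mu$, with $|\mu|\ge3$.

Choose a smooth $g\ge0$ on $\Sigma$ that vanishes near $\gamma$ and whose zero set contains no other complete trajectory. Extend $g$ homogeneously of degree zero, and put
$$F_s=e^{sg}F,\qquad \Sigma_s=\{F_s=1\},\qquad s\in[0,1].$$
Let $W(s)$ be the infimum of $\int_{\mathbb R}g\,dt$ over the complete trajectories on $\Sigma_s$ other than $\gamma$. As in Section 5, $W$ is lower semicontinuous, and $W(s)<\infty$ implies that $\gamma$ has a homoclinic orbit on $\Sigma_s$.

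**Proposition 5.** $\int_0^1W\,ds<\infty$.

*Proof.* Embed a closed ball $B\supset\{F\le3\}$ in a standard symplectic torus so large that $B$ is displaceable. We use contractible orbits and, in this proof, coefficients in $\mathbb Q$. No Novikov ring is needed, and Floer homology vanishes in degrees outside $[-n,n]$. The action of a chain is the largest action of a generator appearing in it.

Usher [U, Theorem 1.1(iv)] proved that there is a constant $\beta$, depending only on the displacement energy of $B$, with the following property. If $K\le0$ is nondegenerate and $|K|\le1$ outside $B$, then every boundary $x$ in $C(K)$ has a primitive of action at most $\mathcal A(x)+\beta$. This property is unaffected by adding a constant to $K$.

Let $\rho<W$ be continuous, with $\int_0^1\rho=2L>0$. We show that $L\le\beta$, which proves the proposition.

**The Hamiltonians.** Choose a smooth $h:[0,\infty)\to(-\infty,0]$ that is constant on $[0,1]$ and zero on $[3,\infty)$, with $h''>0$ on $(1,2)$ and $h''<0$ on $(2,3)$. Put $r_0=3/2$. For a large odd integer $j$, set
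$$k=jT/h'(r_0),\qquad H_s=k\,h(F_s).$$
These Hamiltonians are supported in $B$, and $\partial_sH_s\ge0$.

An orbit on the level $F_s=r$ has action $k\,a(r)$, where $a(r)=h(r)-rh'(r)$. If nonconstant, it is a rescaled closed Reeb orbit on $\Sigma_s$ of period $kh'(r)$. Its weight is $r\int g\,dt\ge\int g\,dt$, where the integral is over that Reeb orbit.

Since $a'=-rh''$, the equation $a(r)=a(r_0)$ has exactly one other solution $r_1$, and $r_1\in(2,3)$. Moreover $h'(r_1)\ne h'(r_0)$. Otherwise we would have
$$a(r_1)-a(r_0)=\int_{r_0}^{r_1}\big(h'-h'(r_0)\big)>0.$$

Put $c=k\,a(r_0)$ and $\mathcal N=[c-L-1,c+L+1]$. As $j\to\infty$, the orbits with action in $\mathcal N$ lie on levels tending to $r_0$ or $r_1$. In particular, their Reeb periods tend to infinity.

Let $S$ consist of those orbits with action in $\mathcal N$ that come from iterates of $\gamma$. It is a finite union of Morse–Bott circles, near which $H_s$ is independent of $s$.

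For large $j$, condition $(*)$ holds for the orbits with action in $\mathcal N$. Otherwise, choose on each offending Reeb orbit a point outside a fixed small neighborhood of $\gamma$. Passing to the limit, as in Section 5, gives $W(s)\le\rho(s)$ for some $s$.

**Indices.** Choose the perturbations $K_i$ of Section 3 so that every circle in $S$ splits into exactly two orbits [CFHW]. Since $\gamma$ is hyperbolic, $\gamma^l$ has index $l\mu$. The two orbits it produces have indices $\pm l\mu+e$ and $\pm l\mu+e+1$. Here the sign is fixed by convention, and $e$ depends only on the sign of $h''$.

For every $K_i$, write $z$ and $z'$ for the two orbits coming from $\gamma^j$ on the level $r_0$. Let their indices be $d$ and $d+1$. Their actions are within $\delta$ of $c$. Because $j$ is odd, the local differential from $z'$ to $z$ vanishes [BO].

The other circles near $r_0$ have $l\ne j$. Those near $r_1$ have $|l-j|$ large, because $h'(r_1)\ne h'(r_0)$. Since $|\mu|\ge3$, for large $j$ we conclude that:

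- no orbit in $\mathcal U$ has index $d-1$;
- $z$ and $z'$ are the only orbits in $\mathcal U$ of indices $d$ and $d+1$;
- $|d|>n$.

**A long-lived class.** Split $[0,1]$ into two intervals on each of which $\int\rho=L$. Let
$$C(K_0)\xrightarrow{\Psi_1}C'\xrightarrow{\Psi_2}C(K_m)$$
be the corresponding composite continuation maps. Put $v=\Psi_1z$ and $w=z^*\Psi_2$.

Then $\mathcal A(v)\le c+\delta$, and $w$ vanishes on chains of action below $c-\delta$. We prove three further properties. In each case, every step has drop at least $-\varepsilon$. So all orbits in the chains considered have action in $\mathcal N$, and Lemma 1 applies.

*(i) $w(v)\ne0$.* A chain of continuation solutions from $z$ to $z$ has total drop at most $\delta$. By Lemma 1(2), it is entirely local. Now apply (F3).

*(ii) $\mathcal A(\partial v)\le c-L+\delta$.* We have $\partial v=\Psi_1\partial z$. Consider a chain contributing a generator of action at least $c-L$. Its continuation solutions join orbits of index $d-1$, so none is local. By Lemma 1(3), its total drop is at least $L-\delta$.

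*(iii) $w(\partial x)=0$ if $\mathcal A(x)<c+L-\delta$.* We may assume that $x$ is a generator of index $d+1$. The number $w(\partial x)=z^*\partial\Psi_2x$ counts continuation chains followed by a Floer trajectory to $z$. By Lemma 1(3), some continuation step must be local, so the chain passes through $z'$. The remaining drop is at most $\delta$, so every later step is local by Lemma 1(2). The final Floer trajectory therefore runs from $z'$ to $z$. The signed count of these trajectories is zero.

Suppose now that $L>\beta$, and take $\varepsilon$ small. By (ii) and Usher's theorem, there is $v'$ of degree $d$ with
$$\partial v'=\partial v,\qquad \mathcal A(v')\le c-L+\beta+\delta.$$
Thus $w(v')=0$.

The cycle $v-v'$ is a boundary, since $|d|>n$. By Usher's theorem again, $v-v'=\partial x$ with $\mathcal A(x)\le c+\beta+\delta$. Property (iii) gives $w(v)=w(\partial x)=0$, contradicting (i). Hence $L\le\beta$. ∎

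*Proof of Theorem C.* By Proposition 5, $\gamma$ has a homoclinic orbit on $\Sigma_s$ for arbitrarily small $s$.

Near any point of a hypersurface, there are Darboux coordinates $(t,E,y)$ in which it is $\{E=0\}$. Replace it by the graph $\{E=K(t,y)\}$, with $K$ small and compactly supported. This composes the transition map across the box with the Hamiltonian diffeomorphism generated by $\pm K$. So the perturbations in Lemmas 3 and 4 can be realized by small perturbations of the hypersurface.

The Baire argument of Section 6, applied to pairs $(\Sigma,\gamma)$ with $|\mu|\ge3$, now proves part 1.

Strict convexity is an open condition, and it implies $\mu\ge n+1\ge3$ for every closed characteristic [HWZ]. A closed characteristic always exists [Ra]. Applying Lemma 4 to its return map shows that hypersurfaces with a hyperbolic closed characteristic are dense. Part 2 follows as in Section 6. ∎
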